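# Bourgain–Brezis theorems for all critical scales and all cocanceling systems on Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a field in a critical Besov, Triebel–Lizorkin or Lorentz–Sobolev space on a Carnot group can be made bounded, inside the same space, by subtracting an element of any invariant subspace that satisfies a spanning condition. We settle the problem of Bousquet, Russ, Wang and Yung on Heisenberg groups and answer their question about the Euclidean range of parameters. We also characterize the maximally hypoelliptic operators that satisfy an $L^1$ Sobolev inequality.

## 1. Background and results

Bourgain and Brezis [BB1, BB2] proved that every $\ell$-form $u\in\dot W^{1,n}(\mathbb R^n)$, $1\le \ell\le n-1$, has the same differential as a form $v\in \dot W^{1,n}\cap L^\infty$. They asked what happens in other critical spaces. The best previous results are the following.

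* **The exterior derivative on $\mathbb R^n$.** Bousquet, Russ, Wang and Yung [BRWY] treated $\dot F^{n/p}_{p,s}$ for $1<p,s<\infty$ and $\ell>n-p$, by means of an approximation theorem. Arsénio [A1] reached all degrees for a sequence of exponents. Dai, Deng, Shi, Wu and Yang [D+] settled the Sobolev scale. Arsénio [A2] obtained further Besov and Triebel–Lizorkin ranges.
* **General operators on $\mathbb R^n$.** Van Schaftingen [VS1, VS2] treated cocanceling operators for the space $\dot W^{1,n}$.
* **Carnot groups.** Wang and Yung [WY] proved the approximation theorem in $\dot W^{1,Q}$ and applied it to $\bar\partial_b$. Extending the two main theorems of [BRWY] to Heisenberg groups is Open problem 1.4 of [BRWY].

The difficulty is to keep $v$ in the critical space. Asking only for $v\in L^\infty$ is dual to estimating $L^1$ fields that satisfy a constraint exactly. For that weaker problem, the endpoint Lorentz and Besov estimates are known in $\mathbb R^n$ [HS, S1, S2], and Lebesgue estimates are known on groups [CVS, BFP, VSY].

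### Notation

Let $G$ be a Carnot group, possibly $\mathbb R^n$. It has identity $0$, dilations $x\mapsto t\cdot x$, Carnot–Carathéodory norm $|x|$ and homogeneous dimension $Q$. Let $\nabla=(X_1,X_2,\dots)$ be the left-invariant horizontal gradient, $\mathcal L=-\sum X_i^2$ and $\Lambda=\mathcal L^{1/2}$. Functions take values in a finite-dimensional Euclidean space $E$.

Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\Delta_k=\chi(2^{-k}\Lambda)-\chi(2^{1-k}\Lambda),\qquad \tilde\Delta_k=\Delta_{k-1}+\Delta_k+\Delta_{k+1}.$$
Throughout, $Y$ is one of the following spaces of sequences $(f_k)_{k\in\mathbb Z}$ of functions:
$$L^{p,r}(\ell^s)\quad(1<p<\infty),\qquad\quad \ell^r(L^p)\quad(1\le p<\infty),\qquad\quad 1\le r,s\le\infty .$$
The space $Y'$ has all exponents conjugated. We write
$$\alpha=Q/p,\qquad q=p',\qquad \|u\|_{Y,\beta}=\|(2^{k\beta}\Delta_ku)_k\|_Y .$$
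These norms include those of $\dot F^\beta_{p,s}$, of $\dot B^\beta_{p,r}$, and of the Sobolev and Lorentz–Sobolev spaces.

The *critical space* $\mathcal X$ consists of the $u\in\mathcal S'$ with $\|u\|_{\mathcal X}:=\|u\|_{Y,\alpha}<\infty$ and
$$\langle u,g\rangle=\sum_k\langle\Delta_ku,g\rangle\quad\text{whenever } g\in\mathcal S,\ \textstyle\int g=0. \tag{1.1}$$
This is the usual realization modulo constants.

### Results

**Theorem 1.** Let $\mathcal N\subset\mathcal S'(G;E)$ be a weak-\* closed subspace, invariant under left translations and dilations. Assume:

> **(S)** every $e\in E$ equals $\theta(0)$ for some Schwartz function $\theta\in\mathcal N$.

Then for every $u\in\mathcal X$ there is $v\in\mathcal X\cap L^\infty$ with
$$u-v\in\mathcal N,\qquad \|v\|_\infty+\|v\|_{\mathcal X}\le C\|u\|_{\mathcal X}.$$

**Corollary 2.**

(a) Let $d_c$ be Rumin's differential on $\ell$-forms on $\mathbb H^n$, $1\le\ell\le2n$, or the exterior derivative on $\ell$-forms on $\mathbb R^n$, $1\le \ell\le n-1$. Let $m$ be its order. For every $\ell$-form $u\in\mathcal X$ there is $v$ with
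$$d_cv=d_cu,\qquad \|v\|_\infty+\|v\|_{\mathcal X}\le C\|d_cu\|_{Y,\alpha-m}.$$

(b) Let $T$ be a homogeneous constant-rank operator with constant coefficients on $\mathbb R^n$. If the spaces $\ker T(\xi)$, $\xi\ne0$, span $E$, then $T[\mathcal X]=T[\mathcal X\cap L^\infty]$.

(c) On $\mathbb R^n$, every $u\in\mathcal X$ can be made bounded by changing $\hat u$ only on the closure of a prescribed nonempty open symmetric cone.

For example, (a) shows that every $f\in L^{n,\infty}(\mathbb R^n)$, $n\ge2$, is the divergence of a bounded field whose gradient is in $L^{n,\infty}$.

Call a left-invariant differential operator $L$ *cocanceling* if no $e\ne0$ satisfies $L(\phi e)=0$ for all scalar $\phi\in C_c^\infty$. In $\mathbb R^n$ this is Van Schaftingen's condition $\bigcap_\xi\ker L(\xi)=\{0\}$.

**Theorem 3.** If $L$ is cocanceling and homogeneous of order $m$, then for $g\in L^1(G;E)$,
$$\|g\|_{Y',-\alpha}\le C\big(\|g\|_1+\|Lg\|_{Y',-\alpha-m}\big).$$

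**Theorem 4.** Suppose $X_1,\dots,X_\kappa$ generate a Lie subalgebra of codimension $c\ge1$. Let $\max(1,Q-c)<p<\infty$ and $1\le s\le\infty$. For every $\delta>0$ and $u\in\dot F^{\alpha}_{p,s}(G)$ there is $v$ with
$$\sum_{i\le\kappa}\|X_i(u-v)\|_{\dot F^{\alpha-1}_{p,s}}\le\delta\|u\|_{\dot F^{\alpha}_{p,s}},\qquad \|v\|_\infty+\|v\|_{\dot F^{\alpha}_{p,s}}\le C_\delta\|u\|_{\dot F^{\alpha}_{p,s}}.$$
In $\mathbb R^n$, where the hypothesis reads $\kappa<\min(p,n)$, the conclusion is false if $1<p<\kappa$.

Theorem 4 and Corollary 2(a) extend Theorems 1.1 and 1.2 of [BRWY] to Heisenberg groups, which settles their Open problem 1.4. Their Open problem 1.3 asks whether the restriction $\kappa<p$ can be dropped in $\mathbb R^n$. The answer is yes for Hodge systems and no for approximation. We do not treat the borderline $p=Q-c$ in Theorem 4, or claim that its range is optimal on nonabelian groups.

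**Theorem 5.** Let $Q\ge2$. Let $T$ be a left-invariant differential operator with values in $E$, homogeneous of order $m\ge1$. Assume it is maximally hypoelliptic, that is, $\|\nabla^mu\|_2\le C\|Tu\|_2$ on $C_c^\infty$. The following are equivalent:

1. $\|\nabla^{m-1}u\|_{L^{Q/(Q-1)}}\le C\|Tu\|_1$ on $C_c^\infty$;
2. $\|\nabla^{m-1}u\|_{L^{Q/(Q-1),1}}\le C\|Tu\|_1$ on $C_c^\infty$;
3. for $e\ne0$, the equation $Tu=e\delta_0$ has no tempered solution.

Van Schaftingen and Yung [VSY] proved (1) when $LT=0$ for some $L$ whose symmetrized symbol is cocanceling. They asked whether their hypotheses are necessary. Section 6 shows that they are not.

For $d$ on $\mathbb R^n$, only the parameter ranges not covered by the works above are claimed as new. The Euclidean cases of Theorem 5, and of the positive part of Theorem 4 with $1<s<\infty$, are known.

### Method

One step of our proof resembles a step of Baldi, Franchi and Pansu [BFP, §§2.1, 3.3]. They cut off at scale $R$, which creates an error on a shell. Scaling bounds this error by $O(1)$. Vanishing averages let them subtract the value of the kernel at one point, which improves the bound to $o(1)$.

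We use a similar subtraction at every point and scale, with a rate. Subtracting the central value of a kernel leaves an error localized near a shell, and averaging over $N$ scales makes it $O(1/N)$; see (4.2). We combine this with the telescoping of $L^1$ norms across scales, an idea taken from [ASW, S1].

## 2. Tools

For a matrix function $\Phi$, set
$$\Phi_kg(x)=2^{kQ}\int\Phi\big(2^k\cdot(x^{-1}y)\big)g(y)\,dy,\qquad W(x)=(1+|x|)^{-Q-1},\qquad \|\Phi\|_*=\sup|\Phi|/W .$$
Let $\Phi_k^*$ be the adjoint operator, $\mathcal M$ the Hardy–Littlewood maximal operator, and $\mathcal S_0$ the space of Schwartz functions whose moments all vanish.

**(T1) Poisson kernel.** The operators $P_t=e^{-t\Lambda}$ form a symmetric Markov semigroup with kernel $p_t(x^{-1}y)$, where $p_t(x)\approx t^{-Q}W(t^{-1}\cdot x)$. This follows by subordination from the two-sided Gaussian bounds [VSC]. In particular, $|\Phi_kg|$ and $|\Phi_k^*g|$ are at most $C\|\Phi\|_*P_{2^{-k}}|g|$.

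**(T2)** For $\phi\in\mathcal S$ and $g\in L^1$,
$$\|\Lambda\phi\|_*<\infty,\qquad \int\phi\,(g-P_tg)=\int_0^t\!\!\int(\Lambda\phi)\,P_\tau g\,dx\,d\tau .$$
The identity is the semigroup equation. For the bound, use
$$\Lambda\phi=\pi^{-1/2}\int_0^\infty\mathcal Le^{-\tau\mathcal L}\phi\;\tau^{-1/2}d\tau \tag{2.1}$$
together with $|\mathcal Le^{-\tau\mathcal L}\phi|\le C_\phi(1+\sqrt\tau+|x|)^{-Q-2}$. To see the latter, let $\mathcal L$ act on $\phi$ for $\tau\le1$ and on the heat kernel for $\tau\ge1$.

**(T3) Littlewood–Paley theory.** If $\psi\in C_c^\infty[0,\infty)$ is constant near $0$, then $\psi(2^{-k}\Lambda)=\Phi_k$ for some $\Phi\in\mathcal S$ [Hu]. The kernel of $\Delta_0$ lies in $\mathcal S_0$. Moreover $\sum\Delta_k=I$ on $\mathcal S_0$, and hence on $\mathcal S'$ modulo polynomials [FM].

By Hölder's inequality, $\|\Delta_ku\|_\infty+2^{-k}\|\nabla\Delta_ku\|_\infty\le C\|u\|_{Y,\alpha}$. So every class modulo polynomials with finite norm has a representative in $\mathcal X$, namely
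$$\sum_{k<0}(\Delta_ku-\Delta_ku(0))+\sum_{k\ge0}\Delta_ku .$$
Bounded functions satisfy (1.1), because $\sum\Delta_kg=g$ in $L^1$ when $\int g=0$.

**(T4) Homogeneous kernels.** Consider a distribution that is smooth off $0$ and homogeneous, up to a homogeneous polynomial times the logarithm of a smooth homogeneous norm. Convolution with it acts continuously on $\mathcal S_0$ [CGGP, §2].

**(T5) Cubes.** There are nested partitions of $G$, modulo null sets, into cubes of size $t=2^{-k}$, $k\in\mathbb Z$. Such a cube has diameter at most $Ct$ and measure $\approx t^Q$ [Ch].

**(T6) Duality.** Call a sequence $(f_k)$ *simple* if it has finitely many nonzero terms, each bounded with compact support. We have $\sum\int|f_k||g_k|\le\|f\|_Y\|g\|_{Y'}$, and each of these two norms is equivalent to the supremum of the pairing over simple sequences in the other unit ball. Hence bounds on $\|w\|_{Y,\beta}$ or $\|X_iw\|_{Y,\beta}$ pass, up to a fixed factor, to weak-\* closed convex hulls in $\mathcal S'$.

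**Lemma 6.** If $\Phi\in\mathcal S$ and $\beta>0$, then
$$\Big\|\sum_k2^{-k\beta}\Phi_k^*f_k\Big\|_{Y,\beta}\le C\|f\|_Y$$
whenever the series converges modulo polynomials.

*Proof.* We claim that
$$2^{(l-k)\beta}|\Delta_l\Phi_k^*f_k|\le C2^{-|l-k|\beta}P_{2^{-l}+2^{-k}}|f_k| .$$
For $l\le k$ this follows from (T1). For $l>k$, take an integer $\nu\ge\beta$. By (T3), $\Delta_l=2^{-2\nu l}\Psi_l\mathcal L^\nu$ for some $\Psi\in\mathcal S$. Also $\mathcal L^\nu\Phi_k^*=2^{2\nu k}(\mathcal L^\nu\Phi)_k^*$. Now (T1) applies again.

The map $(f_k)\mapsto(P_{\tau_k}f_k)$ is bounded on $Y$, uniformly in the times $\tau_k$. This is clear on $\ell^r(L^p)$. It holds on $L^p(\ell^\infty)$ by the maximal theorem, on $L^p(\ell^1)$ by duality, and on $L^{p,r}(\ell^s)$ by interpolation. Summing over $l-k$ finishes the proof. ∎

**Lemma 7.** Let $0\in\mathcal W\subset\mathcal S$. Suppose that for all $g\in\mathcal S$,
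$$\|(2^{-k\alpha}\tilde\Delta_kg)\|_{Y'}\le C_1\|g\|_1+\sup_{w\in\mathcal W}\langle w,g\rangle .$$
Then every $u\in\mathcal X$ with $\|u\|_{\mathcal X}\le1$ equals $v+w$, where $\|v\|_\infty\le C_1$ and $w$ lies in the weak-\* closed convex hull $\mathcal K$ of $\mathcal W+\{\text{constants}\}$.

*Proof.* The set $\{\|v\|_\infty\le C_1\}+\mathcal K$ is convex. It is closed because the first summand is weak-\* compact. If it does not contain $u$, then some $g\in\mathcal S$ satisfies
$$\langle u,g\rangle>C_1\|g\|_1+\sup_{w\in\mathcal K}\langle w,g\rangle .$$
Since $\mathcal K$ contains all constants, $\int g=0$. By (1.1),
$$\langle u,g\rangle=\sum_k\langle\Delta_ku,\tilde\Delta_kg\rangle\le\|(2^{-k\alpha}\tilde\Delta_kg)\|_{Y'},$$
which contradicts the hypothesis. ∎

## 3. Concentration of an arbitrary $L^1$ field

Fix $g\in L^1(G;E)$ and integers $0\le b<a$. Put $A=2^a$ and $t_j=2^{-aj-b}$. Let $\mathcal D_j$ be the family of cubes of size $t_j$. For $B\in\mathcal D_j$, the letter $B'$ denotes a child of $B$, that is, a cube of $\mathcal D_{j+1}$ contained in $B$. For $z\in B$ write $\phi^z(y)=\phi(t_j^{-1}\cdot(z^{-1}y))$. In this section, constants do not depend on $A$ unless written $C_A$.

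Define
$$h_j=P_{t_j}g,\qquad U_j=\frac1{t_{j+1}}\int_0^{t_{j+1}}P_{t_j-\tau}|P_\tau g|\,d\tau .$$
Positivity of the semigroup gives
$$U_j\ge P_{t_j-t_{j+1}}|h_{j+1}|\ge|h_j| . \tag{3.1}$$
For $B\in\mathcal D_j$ set
$$\mu_B=\int_B|h_j|,\qquad M_B=\int_BU_j,\qquad D_B=M_B-\mu_B\ge0 .$$

**Lemma 8.** There is $C_0\ge1$, depending only on $G$, with the following properties. Let $z\in B\in\mathcal D_j$, let $0\le\eta\le1_{\{|x|\le1\}}$, and let $K$ be a Schwartz matrix function. Then:

1. $\sum_{B\in\mathcal D_j}M_B\le\|g\|_1$ and $\sum_j\sum_{B\in\mathcal D_j}D_B\le4\|g\|_1$;
2. $\operatorname{diam}B\le C_0t_j$ and $\sum_{B'}\mu_{B'}\le C_0M_B$;
3. $\int\eta^z|h_{j+1}|\le\big|\int\eta^zh_{j+1}\big|+C_0D_B$;
4. $\big|\int K^zg-\int\eta^zh_{j+1}\big|\le C_0\big(\|K-\eta I\|_*+A^{-1}\|\Lambda K\|_*\big)M_B$.

*Proof.* (1) The first bound is clear. The function $\omega(\tau)=\|P_\tau g\|_1$ is nonincreasing, with values in $[0,\|g\|_1]$, and
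$$\sum_{B\in\mathcal D_j}D_B=\int_0^1\big(\omega(\sigma t_{j+1})-\omega(t_j)\big)\,d\sigma .$$
If $A^{-l-1}<\sigma\le A^{-l}$, the integrand is at most $\omega(t_{j+l+2})-\omega(t_j)$. Its sum over $j$ telescopes to at most $(l+2)\|g\|_1$. Finally, $l\le\log_2(1/\sigma)$ and $\int_0^1(2+\log_2(1/\sigma))\,d\sigma<4$.

(2) By (T1) and (T5), we have $|B|\,p_t(x^{-1}y)\approx W^z(y)$ for $x,z\in B$ and $t_j/2\le t\le t_j$. With (3.1), this gives
$$\int W^z|h_{j+1}|\le CM_B,\qquad \frac1{t_{j+1}}\int_0^{t_{j+1}}\!\!\int W^z|P_\tau g|\,dy\,d\tau\le CM_B . \tag{3.2}$$
Since $W^z$ is bounded below on $B$, (2) follows.

(3) Choose $x\in B$ with $U_j(x)-|h_j(x)|\le D_B/|B|$. Choose a unit vector $e$ with $\langle e,h_j(x)\rangle=|h_j(x)|$. The function $\rho=|h_{j+1}|-\langle e,h_{j+1}\rangle$ is nonnegative, and (3.1) gives $P_{t_j-t_{j+1}}\rho(x)\le D_B/|B|$. Hence $\int\eta^z\rho\le C\int W^z\rho\le CD_B$.

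(4) Write the difference as
$$\int(K-\eta I)^zh_{j+1}+\int K^z(g-h_{j+1}).$$
Apply (T2) to the second term, noting that $\Lambda(K^z)=t_j^{-1}(\Lambda K)^z$. Then use the two bounds in (3.2). ∎

Let $F_j$ equal $t_j^\alpha M_B/|B|$ on each $B\in\mathcal D_j$. Part (4) with $\eta=0$ shows that, for every Schwartz matrix function $\Psi$,
$$2^{-k\alpha}|\Psi_kg|\le C_\Psi F_j\qquad\text{when }2^{-k}=t_j. \tag{3.3}$$

Given $\varepsilon>0$, call $B$ **concentrated** if some child satisfies
$$\mu_{B'}>\varepsilon M_B+C_0D_B. \tag{3.4}$$
Let $F_j^c$ be $F_j$ restricted to the concentrated cubes of $\mathcal D_j$. The next proposition says that all other cubes cost only $\|g\|_1$.

**Proposition 9.** There are $\varepsilon>0$, $A_0$ and $C$, depending only on $G,p,r$, such that for $A\ge A_0$,
$$\|(F_j)\|_{\ell^r(L^q)}\le C_A\|g\|_1+C\|(F^c_j)\|_{\ell^r(L^q)}\qquad(1\le p<\infty), \tag{3.5}$$
$$\Big\|\sum_jF_j\Big\|_{L^{q,r}}\le C_A\|g\|_1+C\Big\|\sup_jF_j^c\Big\|_{L^{q,r}}\qquad(1<p<\infty). \tag{3.6}$$

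*Proof.* On a child $B'$ of $B\in\mathcal D_j$, define $R_{j+1}$, $R^c_{j+1}$ and $S_{j+1}$ as $t_{j+1}^\alpha/|B'|$ times, respectively,
$$\min(\mu_{B'},\varepsilon M_B),\qquad \mu_{B'}1_{\{B\text{ concentrated}\}},\qquad \sigma_{B'}:=D_{B'}+C_0D_B .$$
By the definition of concentration,
$$F_{j+1}\le R_{j+1}+R^c_{j+1}+S_{j+1}. \tag{3.7}$$
Each cube has at most $CA^Q$ children. So by Lemma 8(1), the sum of all the $\sigma_{B'}$ is at most $C_A\|g\|_1$. Since $\alpha=Q/p$, the function $t_j^\alpha1_B/|B|$ has norm $\approx1$ in $L^q$, and also in $L^{q,r}$ when $q<\infty$.

*Proof of (3.5).* For fixed $B$, the numbers $\min(\mu_{B'},\varepsilon M_B)$ have maximum at most $\varepsilon M_B$ and sum at most $C_0M_B$. Their $\ell^q$ norm is therefore at most $C_0\varepsilon^{1/p}M_B$. This gives the first of the following bounds, and Lemma 8(2) gives the second:
$$\|R_{j+1}\|_q\le C\varepsilon^{1/p}\|F_j\|_q,\qquad \|R^c_{j+1}\|_q\le C\|F_j^c\|_q .$$
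For small $\varepsilon$ we obtain
$$\|F_{j+1}\|_q\le\tfrac12\|F_j\|_q+C\|F^c_j\|_q+\|S_{j+1}\|_q .$$
As $\sup_j\|F_j\|_q\le C\|g\|_1$, we may iterate down to $j=-\infty$. Young's inequality on $\mathbb Z$ then gives (3.5).

*Proof of (3.6).* Fix $J$. Let $F$ and $F^c$ be the sums of $F_j$ and $F^c_j$ over $|j|\le J$, and let $V=\max_{|j|\le J}F^c_j$. Let $R$ and $R^c$ be the sums of $R_j$ and $R_j^c$ over $-J<j\le J$. Put $S=F_{-J}+\sum_{-J<j\le J}S_j$. Write $\|\cdot\|$ for the $L^{q,r}$ norm. This space is normable, so
$$F\le R+R^c+S,\qquad \|S\|\le C_A\|g\|_1,\qquad \|F\|<\infty. \tag{3.8}$$

For a set $\Omega$ of finite measure, put $\rho_\Omega=\max_{|j|\le J}\mathbb E_j1_\Omega$, where $\mathbb E_j$ averages over the cubes of $\mathcal D_j$.

**Claim.** Suppose $f_0,f_1\ge0$ satisfy $\int_\Omega f_1\le\int f_0\min(\lambda\rho_\Omega,\gamma)$ for all such $\Omega$. Then
$$\|f_1\|\le(p+q)\,\lambda^{1/p}\gamma^{1/q}\|f_0\| .$$

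Indeed, the dyadic weak type inequality bounds the decreasing rearrangement by $\rho_\Omega^*(\sigma)\le|\Omega|/\sigma$. Take the supremum over $|\Omega|=\tau$ and use the Hardy–Littlewood rearrangement inequality. This gives
$$f_1^*(\tau)\le\int_0^\infty f_0^*(\tau\sigma)\min(\lambda/\sigma,\gamma)\,d\sigma .$$
Minkowski's inequality proves the Claim, because
$$\int_0^\infty\sigma^{-1/q}\min(\lambda/\sigma,\gamma)\,d\sigma=(p+q)\lambda^{1/p}\gamma^{1/q}.$$

On $B\in\mathcal D_j$ we have $R_{j+1}\le C\varepsilon A^{Q-\alpha}F_j$, and also $\int_BR_{j+1}\le C_0A^{-\alpha}\int_BF_j$. Since $F_j$ is constant on $B$, summing over the cubes gives
$$\int_\Omega R\le\int F\min\big(C\varepsilon A^{Q-\alpha}\rho_\Omega,\;C_0A^{-\alpha}\big).$$
The same holds for the pair $R^c,F^c$, without the factor $\varepsilon$. Now $(Q-\alpha)/p=\alpha/q$, so the powers of $A$ cancel in the Claim:
$$\|R\|\le C\varepsilon^{1/p}\|F\|,\qquad \|R^c\|\le C\|F^c\|. \tag{3.9}$$

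It remains to compare the sum $F^c$ with the maximum $V$. We use the usual Carleson embedding argument. Choose $A_0$ with $C_0A_0^{-\alpha}\le\frac12$. For $B\in\mathcal D_j$, Lemma 8(2) gives
$$\int_BF_{j+1}\le\tfrac12\int_BF_j+\int_BS_{j+1}.$$
Summing, we get for every concentrated $B\in\mathcal D_i$ with $|i|\le J$,
$$\sum_{j=i}^J\int_BF_j\le2\int_B(F_i+S)\le2\int_B(V+S).$$
Apply this to the maximal concentrated cubes of generations $|i|\le J$ in which $\Omega$ has density greater than $\sigma$. These cubes are disjoint and lie in $\{\rho_\Omega>\sigma\}$. Hence
$$\int_\Omega F^c=\int_0^1\sum_{|j|\le J}\int_{\{\mathbb E_j1_\Omega>\sigma\}}F_j^c\,dx\,d\sigma\le2\int(V+S)\rho_\Omega .$$
The Claim with $\lambda=\gamma=2$ yields $\|F^c\|\le C\|V+S\|$.

Combine this with (3.8) and (3.9), and take $\varepsilon$ small enough to absorb $\|R\|$. Letting $J\to\infty$ gives (3.6). ∎

From now on $\varepsilon$ is fixed by Proposition 9.

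**Lemma 10 (detection).** Let $0\le\eta\le1_{\{|x|\le1\}}$, with $\eta=1$ on $\{|x|\le C_0/A\}$. Let $K\in\mathcal S$ satisfy
$$\|K-\eta I\|_*+A^{-1}\|\Lambda K\|_*\le\frac{\varepsilon}{2C_0} .$$
If $B$ and $B'$ satisfy (3.4), then $\big|\int K^zg\big|\ge\varepsilon M_B/2$ for all $z\in B'$.

*Proof.* We have $\eta^z=1$ on $B'$. So (3.4) and Lemma 8(3) give $|\int\eta^zh_{j+1}|\ge\varepsilon M_B$. Now apply Lemma 8(4). ∎

## 4. The main estimate, Theorems 1 and 3, and Corollary 2

**Theorem 11.** Let $\Psi$ and $\Theta$ be Schwartz matrix functions with $\Theta(0)=I$. For $g\in L^1(G;E)$,
$$\|(2^{-k\alpha}\Psi_kg)\|_{Y'}\le C\|g\|_1+C\|(2^{-k\alpha}\Theta_kg)\|_{Y'} . \tag{4.1}$$

*Proof.* Put
$$K(x)=\frac1N\sum_{i=0}^{N-1}\Theta(2^i\cdot x),\qquad \eta=\frac1N\sum_{i=0}^{N-1}1_{\{|x|\le2^{-i}\}} .$$
Because $\Theta(0)=I$, we have $|\Theta(x)-1_{\{|x|\le1\}}I|\le C_\Theta\min(|x|,|x|^{-Q-1})$. The dyadic dilates of this bound are summable, so
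$$\|K-\eta I\|_*\le C_\Theta/N . \tag{4.2}$$
Also $\eta=1$ on $\{|x|\le2^{-N}\}$. Choose $N$ large, and then $A\ge A_0$ large, so that Lemma 10 applies.

Let $H_j$ be the maximum of $2^{-k\alpha}|\Theta_kg|$ over $aj+b\le k<aj+b+N$. We have
$$\int K^zg=\frac{t_j^Q}{N}\sum_{i=0}^{N-1}2^{-iQ}\,\Theta_{aj+b+i}\,g(z).$$
By Lemma 10, every concentrated $B\in\mathcal D_j$ has a child on which $F_j\le C_AH_j$. Averaging over $B$ gives $F_j^c\le C_A\mathbb E_jH_j$. Therefore
$$\|F_j^c\|_q\le C_A\|H_j\|_q,\qquad \sup_jF_j^c\le C_A\,\mathcal M\Big(\sup_k2^{-k\alpha}|\Theta_kg|\Big).$$
Insert these bounds in Proposition 9, with $r'$ in place of $r$. Use (3.3) and sum over $b=0,\dots,a-1$. For $Y'=L^{q,r'}(\ell^{s'})$, use also $\ell^1\subset\ell^{s'}\subset\ell^\infty$ and the boundedness of $\mathcal M$ on $L^{q,r'}$. ∎

**Proof of Theorem 1.** By (S), there is a Schwartz matrix function $\Theta$ with $\Theta(0)=I$ whose rows lie in $\mathcal N$. Let $\mathcal W$ consist of the functions
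$$w=\sum_k2^{-k\alpha}\Theta_k^*f_k,\qquad f\text{ simple},\quad\|f\|_Y\le C_2 .$$
If $C_2$ is large, (4.1) and (T6) give the hypothesis of Lemma 7.

Each such $w$ is a superposition of translated and dilated rows of $\Theta$, so it lies in $\mathcal N$. The constants lie in $\mathcal N$ too, since $\theta(t\cdot x)\to\theta(0)$ as $t\to0$. Thus $\mathcal K\subset\mathcal N$. By Lemma 6 and (T6), $\|w\|_{Y,\alpha}\le C$ on $\mathcal K$.

For $\|u\|_{\mathcal X}\le1$, Lemma 7 gives $u=v+w$ with $w\in\mathcal N$ and $\|v\|_\infty+\|v\|_{Y,\alpha}\le C$. By (T3), $v\in\mathcal X$. ∎

**Proof of Theorem 3.** The vectors $L^*\phi(0)$, $\phi\in C_c^\infty$, fill $E$. Otherwise some $e\neq0$ is orthogonal to all of them. By left invariance $\langle e,L^*\phi\rangle\equiv0$ for all $\phi$, which contradicts cocancellation.

Choose $\Phi$ with rows $\phi_i\in C_c^\infty$ such that the matrix $\Theta$ with rows $L^*\phi_i$ has $\Theta(0)=I$. Then $\Theta_kg=2^{-km}\Phi_kLg$. For simple $f$, put $w=\sum2^{-k(\alpha+m)}\Phi_k^*f_k\in\mathcal S$. The series $\sum_lL^*\Delta_lw$ converges uniformly to $L^*w$. Hence, by Lemma 6,
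$$\sum_k\langle2^{-k\alpha}\Theta_kg,f_k\rangle=\langle Lg,w\rangle=\sum_l\langle\Delta_lLg,\tilde\Delta_lw\rangle\le C\|Lg\|_{Y',-\alpha-m}\|f\|_Y .$$
Conclude by (T6) and (4.1). ∎

**Proof of Corollary 2.** (a) Write forms in a left-invariant frame. The operator $d_c$ is left-invariant and homogeneous of positive order, and its complex is exact on smooth forms in positive degrees [R]. A constant $\ell$-form $e$ is therefore closed and equals $d_c\gamma$ for some smooth $\gamma$. If $\zeta\in C_c^\infty$ equals $1$ near $0$, then $\theta=d_c(\zeta\gamma)$ verifies (S) for $\mathcal N=\ker d_c$.

By Theorem 1, it suffices to find $u'\in\mathcal X$ with $d_cu'=d_cu$ and $\|u'\|_{\mathcal X}\le C\|d_cu\|_{Y,\alpha-m}$.

There is a homotopy formula $I=d_cK_0+K_0d_c$ on test forms, where $K_0$ is convolution with a homogeneous kernel that is smooth off $0$. On $(\ell+1)$-forms this kernel has degree $m-Q$. For $\mathbb H^n$ see [BFP, §6.1]; for $\mathbb R^n$ take $K_0=d^*\mathcal L^{-1}$.

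By (T4), the formula extends to $\mathcal S'$ modulo polynomials, and $K_0\tilde\Delta_k=2^{-km}\Phi_k^*$ for some $\Phi\in\mathcal S$. Lemma 6 then gives
$$\|K_0d_cu\|_{Y,\alpha}\le C\|d_cu\|_{Y,\alpha-m}.$$
Let $u'\in\mathcal X$ represent $K_0d_cu$. Then $d_c(u'-u)$ is a polynomial. By (1.1) and scale invariance of $\mathcal X$, its pairing with $2^{-kQ}\phi(2^{-k}\cdot x)$ is $O(2^{-km})$ as $k\to\infty$, for every $\phi\in\mathcal S$. So this polynomial vanishes.

(b) Let $\Pi(\xi)$ be the orthogonal projection onto $\ker T(\xi)$. It is smooth and even on $\xi\ne0$. Take a nonzero radial $\phi\ge0$ in $C_c^\infty(\mathbb R^n\setminus\{0\})$. By the spanning assumption, $\int\phi\,\Pi\,d\xi$ is positive definite. The functions defined by $\hat\theta=\phi\,\Pi e$, $e\in E$, therefore verify (S) for $\ker T$.

(c) Apply Theorem 1 to the distributions whose spectrum lies in the closure of the cone. ∎

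## 5. Proof of Theorem 4

Here $E=\mathbb R$, and we track the dependence on $A$.

**The detector.** By Frobenius' theorem, near $0$ there is a submersion $\pi$ to $\mathbb R^c$ with $\pi(0)=0$ and $X_i\pi=0$ for $i\le\kappa$. Take $[0,1]$-valued cutoffs $\zeta\in C_c^\infty(\mathbb R^c)$ and $\xi\in C_c^\infty(G)$, both equal to $1$ near $0$. Let $\xi$ be supported in the unit ball and in the domain of $\pi$. For $\lambda\ge2$ put
$$\theta(x)=\zeta(\lambda\pi(x))\,\xi(x),\qquad \Sigma=\operatorname{supp}\theta .$$
Then $|\Sigma|\le C\lambda^{-c}$, and $\theta=1$ on $\{|x|\le(C\lambda)^{-1}\}$.

We have $|\mathcal Le^{-\tau\mathcal L}\theta|\le C\min(\lambda^2,\tau^{-1})$ everywhere. For $|x|\ge2$ it is also at most $C(\sqrt\tau+|x|)^{-Q-2}$. By (2.1), $\|\Lambda\theta\|_*\le C\lambda$. So if $\lambda=c_0A$ with $c_0$ small and fixed, Lemma 10 applies with $K=\eta=\theta$ for all large $A$.

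**Its derivatives.** For $i\le\kappa$ we have $X_i\theta=\zeta(\lambda\pi)X_i\xi$. Fix an integer $\nu\ge\alpha$. By (T1),
$$|\Delta_lX_i\theta|\le C\min\big(2^l,\,1,\,(\lambda2^{-l})^{2\nu}\big)\,P_{2^{-l}}1_\Sigma .$$
The first bound comes from moving $X_i$ onto the kernel. The third comes from inserting $\mathcal L^\nu$, as in Lemma 6. Thus, for $\phi\ge0$,
$$\int\phi\sum_l2^{l(\alpha-1)}|\Delta_lX_i\theta|\le C\lambda^{(\alpha-1)_+}\log\lambda\int_\Sigma\mathcal M\phi .$$

The hypotheses on $p$ and $c$ give $(\alpha-1)_+<c/p$. Choose $q_0\in(1,q)$ with $(\alpha-1)_+<c/q_0'$. The operator $\mathcal T\phi=(\mathcal M[(\mathcal M\phi)^{q_0}])^{1/q_0}$ is bounded on $L^q$. Apply Hölder's inequality on $\Sigma$ and rescale. We find $\gamma>0$ such that, for $z\in B\in\mathcal D_j$,
$$\int\phi\sum_l2^{l(\alpha-1)}|\Delta_lX_i\theta^z|\le CA^{-\gamma}\,t_j^{-\alpha}|B|\inf_B\mathcal T\phi . \tag{5.1}$$
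In the same way, $|\Delta_l\theta|\le C\min(1,(\lambda2^{-l})^{2\nu})P_{2^{-l}}1_\Sigma$ gives
$$\int\phi\sum_l2^{l\alpha}|\Delta_l\theta^z|\le C_A\,t_j^{-\alpha}|B|\inf_B\mathcal T\phi . \tag{5.2}$$

**Duality.** Fix $g\in\mathcal S$, an offset $b$, and a finite family of concentrated cubes. Write $t_B$ for the size of $B$, and let $V=\max_Bt_B^\alpha M_B1_B/|B|$ over this family. There are disjoint sets $\Omega_B\subset B$ and a function $f\ge0$ with $\|f\|_p=1$ such that
$$\|V\|_q=\sum_Bc_BM_B,\qquad c_B=\frac{t_B^\alpha}{|B|}\int_{\Omega_B}f .$$
Choose points $z_B$ by Lemma 10, and put $w=\sum_B\pm c_B\theta^{z_B}$, each term at the scale of its cube. With suitable signs, $\langle w,g\rangle\ge\frac\varepsilon2\|V\|_q$.

We have $\sum_B\big(\int_{\Omega_B}f\big)\inf_B\mathcal T\phi\le\int f\,\mathcal T\phi\le C\|\phi\|_q$. So (5.1) and (5.2) show that $w$ belongs to
$$\mathcal W_0=\Big\{w\in\mathcal S:\ \|w\|_{\dot F^\alpha_{p,1}}\le C_A,\quad\|X_iw\|_{\dot F^{\alpha-1}_{p,1}}\le CA^{-\gamma}\text{ for }i\le\kappa\Big\}.$$
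Exhaust the concentrated cubes, apply (3.3) and (3.6) with $r=q$, and sum over $b$. This gives
$$\Big\|\sum_k2^{-k\alpha}|\tilde\Delta_kg|\Big\|_q\le C_A\|g\|_1+Ca\sup_{w\in\mathcal W_0}\langle w,g\rangle .$$
Apply Lemma 7 with $\mathcal W=Ca\,\mathcal W_0$, and use (T6). We obtain the theorem with $\delta=Ca2^{-a\gamma}$, which tends to $0$ as $a\to\infty$.

**Failure in $\mathbb R^n$ for $p<\kappa$.** Write $\nabla'=(\partial_1,\dots,\partial_\kappa)$ and choose $p<p_1<\kappa$. For $w\in\dot F^\alpha_{p,s}$, Sobolev's inequality in the first $\kappa$ variables and Bernstein's inequality give
$$\|\Delta_kw\|_\infty\le C2^{k(n/p_1-1)}\|\Delta_k\nabla'w\|_{p_1}.$$
Jawerth's embedding $\dot F^{\alpha-1}_{p,s}\subset\dot B^{n/p_1-1}_{p_1,p}$ [J] then yields
$$\Big(\sum_k\|\Delta_kw\|_\infty^p\Big)^{1/p}\le C\|\nabla'w\|_{\dot F^{\alpha-1}_{p,s}} . \tag{5.3}$$

Let $\phi$ be the kernel of $\Delta_0$, and put $u_J=\sum_{k=1}^J\phi(2^kx)$. Then
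$$\sum_k2^{k\alpha}|\Delta_ku_J|\le C\sum_{k=0}^{J+1}2^{k\alpha}W(2^kx),$$
so $\|u_J\|_{\dot F^\alpha_{p,s}}\le CJ^{1/p}$. Since $\hat\phi\ge0$, there is $c_1>0$ with $\Delta_ku_J(0)\ge c_1$ for $1\le k\le J$.

Suppose $u_J=v+w$ as in the theorem. The operators $\sum_{k=1}^J\Delta_k$ are uniformly bounded on $L^\infty$. So (5.3) and Hölder's inequality give
$$c_1J\le\sum_{k=1}^J\Delta_k(v+w)(0)\le CC_\delta J^{1/p}+C\delta J .$$
This is impossible when $\delta$ is small and $J$ is large. ∎

## 6. Proof of Theorem 5

By [VSY, §3], $T^*T$ has a fundamental solution $\Gamma=\Gamma_0+P\log\|x\|$. Here $\Gamma_0$ is smooth off $0$ and homogeneous of degree $2m-Q$, $P$ is a homogeneous polynomial of that degree (possibly zero), and $\|x\|$ is a smooth homogeneous norm. Any left- or right-invariant derivative of $\Gamma$ of total homogeneous order $j>2m-Q$ is therefore homogeneous of degree $2m-Q-j$.

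Put
$$K=T\Gamma,\qquad u_e(y)=K(y^{-1})^{\mathsf T}e,\qquad E_0=\{\theta(0):\theta\in\mathcal S,\ T^*\theta=0\}.$$

**Step 1: $Tu=e\delta_0$ is solvable in $\mathcal S'$ if and only if $e\perp E_0$, and then $u_e$ is a solution.**

If $Tu=e\delta_0$ and $\theta\in\mathcal S$ satisfies $T^*\theta=0$, then $\langle e,\theta(0)\rangle=\langle u,T^*\theta\rangle=0$.

Conversely, let $e\perp E_0$ and $\phi\in\mathcal S_0$. By (T4), the function
$$\theta(x)=\phi(x)-\int K(y^{-1}x)\,T^*\phi(y)\,dy$$
is Schwartz. It satisfies $T^*\theta=0$, because $T^*K=\delta_0I$. Hence
$$0=\langle e,\theta(0)\rangle=\langle e\delta_0-Tu_e,\phi\rangle .$$
So $e\delta_0-Tu_e$ is a polynomial. It is homogeneous of degree $-Q$, and therefore vanishes.

**Step 2: (3) implies (2).** By Step 1, $E_0=E$. Choose $\Theta\in\mathcal S$ with $\Theta(0)=I$ and rows in $\ker T^*$. For $u\in C_c^\infty$ and $g=Tu$, we then have $\Theta_kg=0$ for all $k$.

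From $T^*K=\delta_0I$ and left invariance, $u(x)=\int K(x^{-1}y)^{\mathsf T}g(y)\,dy$. Differentiating $m-1$ times produces a kernel that is smooth off $0$ and homogeneous of degree $1-Q$. Cut this kernel into dyadic shells. This gives
$$\nabla^{m-1}u=\sum_k2^{-k}\Psi_kg\qquad\text{for some }\Psi\in C_c^\infty .$$
Apply Theorem 11 with $p=Q$ and $Y'=L^{q,1}(\ell^1)$.

**Step 3.** Clearly (2) implies (1). Suppose that (3) fails, so that $Tu_e=e\delta_0$ for some $e\ne0$. Then $\nabla^{m-1}u_e$ is a nonzero function, homogeneous of degree $1-Q$. It is not in $L^{Q/(Q-1)}$ near $0$.

Let $\zeta\in C_c^\infty$ equal $1$ near $0$. Then $T(\zeta u_e)$ is a finite measure. Mollifying on the left commutes with left-invariant derivatives, so (1) would force $\nabla^{m-1}(\zeta u_e)\in L^{Q/(Q-1)}$. Thus (1) fails. ∎

**The question of Van Schaftingen and Yung.** On $\mathbb H^1$, let $Z=[X_1,X_2]$ and $Tu=(\mathcal Lu,Zu)$. This operator is maximally hypoelliptic because $\mathcal L$ is. If $Tu=e\delta_0$, then $e_1Z\delta_0=e_2\mathcal L\delta_0$, since $Z$ is central. This forces $e=0$. By Theorem 5,
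$$\|\nabla u\|_{L^{4/3,1}}\le C\big(\|\mathcal Lu\|_1+\|Zu\|_1\big).$$
On the other hand, suppose $LT=0$. Applying this identity to $e^{i(\xi_1x_1+\xi_2x_2)}$ shows that the symmetrized symbol of $L$ annihilates $(1,0)$ for every $\xi$. So no compatible $L$ has a cocanceling symmetrized symbol, and the condition in [VSY] is not necessary.
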